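\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\D}{{\mathbb{D}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\Prob}{{\mathbb{P}}}
\newcommand{\Exp}{{\mathbb{E}}}
\newcommand{\one}{{\mathbf{1}}}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Bounded orthogonal polynomials]{Bounded orthogonal polynomials beyond the Szeg\H{o} class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the orthonormal polynomials of a compactly supported measure with density $w$, on the line or the
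circle, are bounded at almost every point of any interval on which $\log(2+|\log w|)\in L^\gamma$ for some
$\gamma>2$. We also show that on the circle no exponent $\gamma<1$ suffices.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\mu=w(x)\,dx+d\mu_{\rm s}$ be a probability measure on $\R$ with compact, infinite support. Its orthonormal
polynomials solve the eigenvalue equation of a bounded Jacobi matrix,
\begin{equation}\label{E:Jacobi}
xp_n=a_{n+1}p_{n+1}+b_{n+1}p_n+a_np_{n-1}.
\end{equation}
Likewise, an infinitely supported probability measure $d\mu=w(\theta)\frac{d\theta}{2\pi}+d\mu_{\rm s}$ on the unit
circle has orthonormal polynomials $\varphi_n$, whose recurrence is governed by the Verblunsky coefficients
$\alpha_n\in\D$; see \cite{Simon}.

Steklov conjectured that such polynomials are bounded in $n$ if $w$ is bounded below. Rakhmanov, \cite{Rakh}, showed
that this can fail at a point; see also \cite{ADT}. The assertion that all solutions of \eqref{E:Jacobi} are bounded
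at \emph{almost every} point where $w>0$ became known as the Schr\"odinger conjecture, \cite{MMG}. It was disproved by
Avila, \cite{Avila}. This leaves the question of how small $w$ may be before boundedness almost everywhere is lost.

The natural candidate for a threshold is the Szeg\H{o} condition, $\log w\in L^1$. We show that the threshold lies a
whole logarithm further out, and that only the behaviour of $w$ near the point in question matters. Our hypothesis on
an open interval $I$ is
\begin{equation}\label{E:loglog}
\int_I \bigl[\log\bigl(2+|\log w|\bigr)\bigr]^\gamma<\infty .
\end{equation}
Nothing is assumed about $\mu_{\rm s}$, nor about $\mu$ outside $I$. We begin with the line.

\begin{theorem}\label{T:J}
Suppose \eqref{E:loglog} holds for some $\gamma>2$. Then for almost every $x\in I$, all solutions of
\eqref{E:Jacobi} are bounded; in particular, $\sup_n|p_n(x)|<\infty$. If in addition $a_n\to1$ and $b_n\to0$, then
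$$
p_n(x)^2-xp_n(x)p_{n-1}(x)+p_{n-1}(x)^2\to\frac{\sqrt{4-x^2}}{2\pi w(x)}\qquad\text{for almost every $x\in I$.}
$$
\end{theorem}

\begin{theorem}\label{T:C}
Suppose a measure on the circle obeys \eqref{E:loglog} for some $\gamma>2$. Then for almost every $\theta\in I$, the
sequence $|\varphi_n(e^{i\theta})|$ is bounded above and away from zero. If in addition $\alpha_n\to0$, then
\begin{equation}\label{E:modulus}
w(\theta)\,|\varphi_n(e^{i\theta})|^2\to1\qquad\text{for almost every $\theta\in I$.}
\end{equation}
\end{theorem}

When $I$ is the whole circle, $\alpha_n\to0$ is automatic by Rakhmanov's Theorem, \cite[Ch.~9]{Simon}.
The next result shows that the double logarithm is the correct scale.

\begin{theorem}\label{T:X}
Let $\Phi:[0,\infty)\to[0,\infty)$ be non-decreasing with $\Phi(t)=o(t)$ as $t\to\infty$. There is an absolutely
continuous probability measure on the circle, with $w>0$ almost everywhere, such that
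$$
\int_0^{2\pi}\Phi\bigl(\log(2+|\log w|)\bigr)\,d\theta<\infty
\quad\text{and}\quad \sup_n|\varphi_n(e^{i\theta})|=\infty\ \text{ for almost every $\theta$.}
$$
\end{theorem}

Thus Theorem~\ref{T:C} is false for every $\gamma<1$. We do not know what happens for $1\le\gamma\le2$, and we have
constructed the counterexample only on the circle.

Averages over $n$ have long been understood. M\'at\'e, Nevai, and Totik, \cite{MNT}, proved \eqref{E:modulus} in the
Ces\`aro sense for Szeg\H{o} measures, and Totik, \cite{Totik}, treated regular measures under a local Szeg\H{o}
condition; see also \cite{BN,LS}. Without averaging, the problem is a nonlinear form of Carleson's theorem on Fourier
series, \cite{Carleson}. Christ and Kiselev, \cite{CK}, obtained bounded eigenfunctions for potentials in $L^p$ with
$p<2$. Muscalu, Tao, and Thiele, \cite{MTT}, reached $p=2$ in a Cantor group model.

The closest earlier result is due to Poltoratski, \cite{Polt}; see also \cite{Polt2}. He proved the analogue of
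\eqref{E:modulus} for Dirac systems with real $L^2$ potentials, whose spectral measures obey the Szeg\H{o} condition on
the whole line. For Szeg\H{o} measures on the circle, Bessonov and Denisov, \cite{BD}, showed that \eqref{E:modulus} is
equivalent to a condition on the zeros of $\varphi_n$. Denisov, \cite{Den1,Den2}, showed that the corresponding
asymptotics with the phase included can fail in this class. The positive results just listed all rest on the
finiteness of a logarithmic integral. By contrast, \eqref{E:loglog} allows $\int\log w=-\infty$ on every subinterval
of $I$, and places no decay condition on the coefficients.

We use a recurrence that appears in Killip's treatment of $\beta$-ensembles, \cite{Killip}. He encodes the polynomials through a
M\"obius recurrence for Blaschke products $B_n$, and uses the mean value principle for $\log(1-\alpha_nB_n)$ to make
the Pr\"ufer phase a martingale. There the coefficients are random. Here they are fixed, and we let the spectral
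parameter perform a random walk instead. The mean value principle is applied to $\log(1-f_nB_n)$, where $f_n$ is the
Schur function of $\alpha_n,\alpha_{n+1},\ldots$. It produces a supermartingale that takes the place of Bessel's
inequality. Since $|1-f_nB_n|\le2$, the set where $w$ is very small can be discarded at a cost that depends only on its
density. This is what takes us outside the Szeg\H{o} class.

Several other ideas are borrowed. Sorting time-frequency boxes by size, counting them, and balancing the count against
an exponential estimate is Carleson's scheme, \cite{Carleson}; compare also \cite{MTT,Sjolin}. Cutting a system at the
value $f_n(z)$, so that entropy is additive, is from \cite{BD}. Inequality \eqref{E:harm} is in the spirit of
\cite{BP,Khr}. The counterexample uses slowly deformed periodic coefficients, as in \cite{Avila}. Its period is
Fej\'er's classical polynomial; related coefficients appear in \cite{DR}.

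\subsection*{Notation}
We use $X\lesssim Y$ for $X\le CY$, where $C$ depends at most on $\gamma$ and the constants in
Definition~\ref{D:sys}. The upper half-plane is $\HH$, and $P[g]$ is the Poisson integral of $g$ in $\HH$. A dyadic
interval $\omega$ has \emph{generation} $j$ if $|\omega|=2^{-j}$. The point at height $|\omega|$ above its centre is
$z_\omega$. Writing $N\omega$ for the closed concentric dilate, we define two boxes in $\HH$:
$$
Q_\omega=5\omega\times\bigl[\tfrac18|\omega|,2|\omega|\bigr],\qquad
Q'_\omega=3\omega\times\bigl[\tfrac14|\omega|,|\omega|\bigr].
$$

\section{Background}

\subsection{M\"obius recurrences}
On the unit disk we use
$$
\rho(u,v)=\Bigl|\frac{u-v}{1-\bar vu}\Bigr|,\qquad d=\artanh\rho,\qquad V=-\log(1-\rho^2)=\log\cosh^2d .
$$
Thus $d$ is the hyperbolic metric; its counterpart on $\HH$ is $|dz|/(2\Im z)$. Diameters refer to $d$. By the
Schwarz--Pick Lemma, analytic maps do not increase $d$. We have $\rho^2\le V\le\min(d^2,2d)$ and
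\begin{equation}\label{E:cos}
V(u,\bar v)=V(u,0)+V(v,0)+\log|1-uv|^2 .
\end{equation}

A M\"obius map $S$ with $S(\overline\D)\subset\D$ can be written as $u\mapsto U_1(\kappa U_2u)$, where $U_1,U_2$ are
automorphisms of $\D$ and $0<\kappa<1$. The number $\kappa=\kappa(S)$ is the Lipschitz constant of $S$ for $d$, so it is
submultiplicative. Moreover, $\diam S(\D)=2\artanh\kappa(S)$.

Put $S^\dagger u=1/S^{-1}(1/u)$. If $S$ maps $\D$ into itself, then so does $S^\dagger$. Also
$(ST)^\dagger=T^\dagger S^\dagger$ and $\kappa(S^\dagger)=\kappa(S)$. If $S$ is an automorphism, then
$\overline{S^\dagger\bar u}=S^{-1}u$.

\begin{definition}\label{D:sys}
An \emph{admissible system} consists of M\"obius maps $S_n(z)$, given by invertible matrices that are entire in $z$,
and analytic functions $f_n:\HH\to\D$ with $f_n(z)=S_n(z)f_{n+1}(z)$ for $n\ge0$. We require that $S_n(z)$ map $\D$
into $\D$ for $z\in\HH$ and be an automorphism for $z\in\R$. Writing $S_{l,m}=S_l\circ\cdots\circ S_{m-1}$, we also
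require that for $x\in\R$, $0<y\le1$ and $u\in\D$,
\begin{gather}
\label{H1} \kappa\bigl(S_{n,n+2}(x+iy)\bigr)\le e^{-cy}\quad\text{for some $c>0$},\\
\label{H2} d\bigl(S_n(x+iy)u,\,S_n(x)u\bigr)\lesssim y\,e^{2d(0,u)},\\
\label{H3} \sup\nolimits_n d(0,f_n(i))<\infty .
\end{gather}
\end{definition}

The maps $S_{n,m}(x)$ are isometries. Hence, if $z=x+iy$ and $d(0,f_m(z))\le R$ for all $m$, summing \eqref{H2} gives
\begin{equation}\label{E:transport}
d\bigl(f_n(z),\,S_{n,p}(x)f_p(z)\bigr)\lesssim(p-n)\,y\,e^{2R},\qquad n\le p .
\end{equation}

Given $a\in\D$, define analytic functions $B_n:\HH\to\D$ by
\begin{equation}\label{E:B}
B_0=\bar a,\qquad B_{n+1}(z)=S_n(z)^\dagger B_n(z).
\end{equation}
On the circle this is the Blaschke product recurrence used in \cite{Killip}, started from an interior point. For real
$t$ we have $\overline{B_n(t)}=S_{0,n}(t)^{-1}a$. The boundary values therefore obey
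\begin{equation}\label{E:conserved}
\rho\bigl(f_n(t),\overline{B_n(t)}\bigr)=\rho(f_0(t),a)\qquad\text{for all $n$ and almost every $t$.}
\end{equation}

\subsection{Pairs of analytic functions}
Let $F,G:\HH\to\D$ be analytic. For an automorphism $U$, the functions $UF$ and $\overline{U\bar G}$ are again
analytic, and passing to them does not change $d(F,\bar G)$. We can thus arrange that $F$ vanishes at any given point
$z$. We call this \emph{normalizing at $z$}.

\begin{lemma}\label{L:pair}
If $d(F,\bar G)\le\sigma$ on $Q_\omega$, then
\begin{equation}\label{E:grad}
\diam F(Q'_\omega)\lesssim\sigma .
\end{equation}
If $|G|<1$ almost everywhere on $\R$, then for $z\in\HH$,
\begin{equation}\label{E:harm}
\rho\bigl(F(z),\overline{G(z)}\bigr)\le2P\bigl[\rho(F,\bar G)\bigr](z).
\end{equation}
If moreover $|F|<1$ almost everywhere off a set $E\subset\R$, then with $v=F(z)$,
\begin{equation}\label{E:cut}
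P\bigl[\one_{E^c}\{V(F,v)+V(v,\bar G)\}\bigr](z)\le P\bigl[\one_{E^c}V(F,\bar G)\bigr](z)+2P[\one_E](z).
\end{equation}
\end{lemma}

\begin{proof}
Normalize at $z$. The function $F-\bar G$ is bounded and harmonic, and $|F-\bar G|\le2\rho(F,\bar G)$. At $z$ its
modulus equals $\rho(F,\bar G)$, which gives \eqref{E:harm}. Its $\partial$-derivative is $F'$. So under the first
hypothesis, the hyperbolic derivative of $F$ is $O(\sigma/|\omega|)$ at every $z\in Q'_\omega$. This gives
\eqref{E:grad}.

The mean value inequality gives $P[\log|1-FG|^2](z)\ge\log|1-F(z)G(z)|^2=0$. As $\log|1-FG|^2\le\log4<2$, it follows
that
$$
P\bigl[\one_{E^c}\log|1-FG|^2\bigr](z)\ge-2P[\one_E](z).
$$
Combining this with \eqref{E:cos} proves \eqref{E:cut}.
\end{proof}

\subsection{The random walk}
Let $\omega_*$ be a dyadic interval of generation $j_*$. The \emph{walk over $\omega_*$} is $Z_j=X_j+i2^{-j}$ for
$j\ge j_*-1$. Here $X_{j_*-1}$ is the centre of $\omega_*$, and the increments $X_j-X_{j-1}$ are independent Cauchy
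variables of scale $2^{-j}$. The limit $X_\infty$ exists almost surely. Since the Cauchy density is the Poisson kernel,
any Poisson integral evaluated along $Z_j$ is a martingale.

\begin{lemma}\label{L:walk}
Let $\omega'\subsetneq\omega\subset\omega_*$ be dyadic, of generations $j'>j$. Let $A\subset\omega$ and
$A'\subset\omega'$ be intervals of relative length $\eta$. Then
\begin{gather}
\label{E:hit1}\Prob\{X_j\in\omega,\ X_\infty\in\omega\}\gtrsim|\omega|/|\omega_*|,\\
\label{E:hit2}\Prob\{X_j\in A,\ X_{j'}\in A',\ X_\infty\in\omega'\}\gtrsim\eta^2|\omega'|/|\omega_*| .
\end{gather}
\end{lemma}

\begin{proof}
The variables $X_j-X_{j_*-1}$, $X_{j'}-X_j$ and $X_\infty-X_{j'}$ are independent and Cauchy, with scales comparable
to $|\omega_*|$, $|\omega|$ and $|\omega'|$. So the density of $(X_j,X_{j'},X_\infty)$ is
$\gtrsim(|\omega_*||\omega||\omega'|)^{-1}$ on $\omega\times\omega'\times\omega'$. This is \eqref{E:hit2}, and
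\eqref{E:hit1} is proved in the same way.
\end{proof}

\subsection{Uniform boundary values}
Theorems~\ref{T:J} and~\ref{T:C} both follow from the next statement. Put $M_k=2^{2^k}$ and
$$
E_k=\{t\in\R:\ d(0,f_0(t))>M_k\}.
$$
Points where $|f_0(t)|=1$ are included in $E_k$.

\begin{prop}\label{P:main}
Consider an admissible system and fix $\gamma>2$. Let $\Omega_K$ be the set of $x\in\R$ such that
\begin{equation}\label{E:thin}
P[\one_{E_k}](x+iy)\le2^{-\gamma k}\qquad\text{whenever $k\ge K$ and $0<y\le1/M_k$.}
\end{equation}
Then for almost every $x\in\bigcup_K\Omega_K$,
\begin{equation}\label{E:concl}
\sup_nd(0,f_n(x))<\infty\qquad\text{and}\qquad\lim_{y\downarrow0}\,\sup_nd\bigl(f_n(x+iy),f_n(x)\bigr)=0 .
\end{equation}
In particular, \eqref{E:concl} holds almost everywhere on any open interval $I$ for which
$\log(2+d(0,f_0))\in L^\gamma(I)$.
\end{prop}

The last assertion follows quickly from the first. Its hypothesis gives $\sum_k2^{\gamma k}|E_k\cap I|<\infty$. By the
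Hardy--Littlewood inequality and the Borel--Cantelli Lemma, almost every $x$ satisfies
$\sup_yP[\one_{E_k\cap I}](x+iy)\le2^{-\gamma k-1}$ for all large $k$. The complement of $I$ contributes only
$O(y/\dist(x,I^c))$ to \eqref{E:thin}.

\section{Proof of Proposition~\ref{P:main}}

\subsection{An exponential estimate}
We first show that $F$ rarely travels far while it stays close to $\bar G$. Write $\omega_j(x)$ for the dyadic interval
of generation $j$ that contains $x$.

\begin{lemma}\label{L:tree}
Let $F,G:\HH\to\D$ be analytic and let $\omega_*$ be dyadic of generation $j_*$. Let $R\ge1$, let $q\ge1$ be an
integer, and let $\sigma>0$ be less than a suitable absolute constant. Call $\omega$ \emph{small} if
$d(F,\bar G)\le\sigma$ on $Q_\omega$. Then the following holds for all $x\in\omega_*$ outside a set of measure
$O(2^{-q}\sigma^{-4}e^{8R}|\omega_*|)$. If $j_*\le j_1\le j_2$, if $d(0,F(x+i2^{-j}))\le R$ for $j_*\le j\le j_2$, and
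if $\omega_j(x)$ is small for $j_1\le j\le j_2$, then
$$
d\bigl(F(x+i2^{-j_1}),F(x+i2^{-j_2})\bigr)\lesssim q\sigma .
$$
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$ be a large absolute constant, and assume $\Lambda\sigma\le1$. The \emph{successors} of $\omega$ are
the maximal dyadic $\omega'\subset\omega$ with $d(F(z_{\omega'}),F(z_\omega))>\Lambda\sigma$. The \emph{stopping
intervals} are $\omega_*$, its successors, their successors, and so on. A successor $\omega'$ of $\omega$ is
\emph{calm} if every dyadic interval between $\omega'$ and $\omega$, inclusive, is small.

\emph{Step 1: the calm successors of $\omega$ have total length at most $\frac12|\omega|$.}
Take a finite non-empty family of them. Normalize at $z_\omega$ and set
$$
H=2\sigma^2-2\log(1-FG).
$$
By \eqref{E:cos}, $\Re H\ge\sigma^2+V(F,0)$ on $Q_{\omega''}$ for every small $\omega''$. As $H(z_\omega)=2\sigma^2$
and $\Re H>0$ on $Q_\omega$, we have $|H|\lesssim\sigma^2$ on $Q'_\omega$. For $s\in3\omega$, put
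$$
\Gamma(s)=\min\Bigl\{|\omega|,\ \min_{\omega'}\bigl(|\omega'|+\dist(s,\omega')\bigr)\Bigr\},
$$
where $\omega'$ runs over our family. This function is $1$-Lipschitz and equals $|\omega|$ at the ends of $3\omega$.

If $\Gamma(s)\le y<|\omega|$, then $|\omega'|+\dist(s,\omega')\le y$ for some $\omega'$. The dyadic interval
$\omega''\supset\omega'$ with $\frac12|\omega''|<y\le|\omega''|$ is small, and $s+iy\in Q'_{\omega''}$. Hence $\Re H>0$
on the closed region between the graph of $\Gamma$ and height $|\omega|$. By Cauchy's Theorem, $H^{1/4}$ has the same
integral over the graph as over the top. Along the graph, $|\arg(H^{1/4}\,dz)|\le\frac\pi8+\frac\pi4$. Taking real
parts, as in the proof of Kolmogorov's theorem on conjugate functions, we obtain
$$
\int_{3\omega}\bigl|H(s+i\Gamma(s))\bigr|^{1/4}\,ds\lesssim\sigma^{1/2}|\omega| .
$$

The intervals $\omega'$ are disjoint, so $\frac14|\omega'|\le\Gamma\le|\omega'|$ on the middle half of $\omega'$.
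There Harnack's inequality gives
$$
|H(s+i\Gamma(s))|\gtrsim\Re H(z_{\omega'})\ge V(F(z_{\omega'}),0)\gtrsim\Lambda^2\sigma^2 .
$$
Thus $\Lambda^{1/2}\sum|\omega'|\lesssim|\omega|$, and the claim holds once $\Lambda$ is large.

\emph{Step 2: counting stopping intervals.}
Let $\mathcal A$ consist of the stopping intervals $\omega$ such that $d(0,F(z_{\omega''}))\le R+1$ for all dyadic
$\omega''$ with $\omega\subset\omega''\subset\omega_*$. Put $\lambda=\sigma e^{-2R-2}$. If $\omega'\in\mathcal A$ is a
successor of the stopping interval $\omega$, then $|F(z_{\omega'})-F(z_\omega)|\ge\lambda$.

Run the walk over $\omega_*$, and let $j<j'$ be the generations of $\omega$ and $\omega'$. Since $|F'(z)|\le1/\Im z$,
applying \eqref{E:hit2} to concentric intervals with $\eta=\lambda/2$ gives
$$
\Prob\bigl\{X_\infty\in\omega',\ |F(Z_{j'})-F(Z_j)|\ge\tfrac\lambda2\bigr\}\gtrsim\lambda^2|\omega'|/|\omega_*| .
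$$
The time intervals $(j,j']$ belonging to different $\omega'\ni X_\infty$ are disjoint.

Now mark the successive times at which the martingale $F(Z_j)$ has moved by at least $\lambda/4$ since the previous
mark, the first mark being the start. Its increments between marks are orthogonal and $|F|\le1$, so the expected number
of marks is $O(\lambda^{-2})$. Any interval $(j,j']$ with $|F(Z_{j'})-F(Z_j)|\ge\lambda/2$ contains a mark. Summing over
$\omega'$, we find
$$
\sum_{\omega\in\mathcal A}|\omega|\lesssim\lambda^{-4}|\omega_*| .
$$

\emph{Step 3.} Discard every interval obtained from a member of $\mathcal A$ by passing to a calm successor $q$ times.
By Steps~1 and~2, the discarded set has the stated measure. Let $x$ lie outside it and let $j_1,j_2$ be as in the
lemma. The stopping intervals among $\omega_{j_1}(x),\ldots,\omega_{j_2}(x)$ belong to $\mathcal A$, and each after the
first is a calm successor of the one before. So there are at most $q$ of them. They divide $[j_1,j_2]$ into at most
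$q+1$ blocks, in each of which $F(z_{\omega_j(x)})$ stays within $\Lambda\sigma$ of one point. By \eqref{E:grad}, it
costs $O(\sigma)$ to pass from one block to the next, or from $z_{\omega_j(x)}$ to $x+i2^{-j}$.
\end{proof}

\subsection{A supermartingale}
Set $\sigma_k=2^{-(\gamma+2)k/4}$. The hypothesis $\gamma>2$ enters only through the two facts
\begin{equation}\label{E:sigma}
2^{-\gamma k}=o(\sigma_k^2)\qquad\text{and}\qquad\varepsilon_K:=\sum_{k\ge K}2^k\sigma_k\to0 .
\end{equation}

Let $x_0$ be a Lebesgue point of $f_0$ with $a:=f_0(x_0)\in\D$. Define $B_n$ by \eqref{E:B}, and put
$$
\Delta_n(z)=d\bigl(f_n(z),\overline{B_n(z)}\bigr).
$$
We take $K$ large, in particular so that $d(0,a)\le M_K$. We then take a short dyadic interval $\omega_0\ni x_0$, of
generation $j_0\ge2^K$.

Call $x\in\omega_0\cap\Omega_K$ \emph{regular} if $P[\rho(f_0,a)](x+iy)\le\sigma_K^2$ for all $y\le|\omega_0|$. If
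$\omega_0$ is short enough, the points of $\omega_0\cap\Omega_K$ that are not regular have measure at most
$\frac14|\omega_0|$. Indeed, the complement of $N\omega_0$ contributes $O(1/N)$ to this Poisson integral. For fixed $N$
we have $\int_{N\omega_0}\rho(f_0,a)=o(|\omega_0|)$, so the Hardy--Littlewood inequality handles the rest.

Call a dyadic $\omega\subset\omega_0$ regular if it contains a regular point. Let $j$ be its generation. By
\eqref{E:conserved}, \eqref{E:harm}, \eqref{E:thin} and Harnack's inequality, we have on $Q_\omega$
\begin{equation}\label{E:regular}
\sup_n\Delta_n\le\sigma_K,\qquad\text{and}\qquad P[\one_{E_k}]\lesssim2^{-\gamma k}\ \text{ if $k\ge K$ and $j\ge2^k$.}
\end{equation}
The next lemma is our substitute for Bessel's inequality.

\begin{lemma}\label{L:count}
For each $k>K$ there is a family $\mathcal T_k$ of pairs $(p,\omega')$, with $p\ge0$ an integer and
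$\omega'\subset\omega_0$ dyadic, such that
\begin{equation}\label{E:count}
\sum_{(p,\omega')\in\mathcal T_k}|\omega'|\lesssim M_k\sigma_k^{-2}|\omega_0|
\end{equation}
and the following holds. If $\omega$ is regular of generation $j\ge2^k$ and $\Delta_n>\sigma_k$ somewhere on
$Q_\omega$, then some $(p,\omega')\in\mathcal T_k$ has $\omega'\supset\omega$ and $|p-n|\le2^{k+j+1}$.
\end{lemma}

\begin{proof}
Put $(0,\omega_0)$ into $\mathcal T_k$. This takes care of the pairs $(n,\omega)$ in the statement with $n<2^{k+j}$.
Call the remaining pairs \emph{heavy}, and give each the \emph{window} $[n-2^{k+j},n+2^{k+j}]$. Go through the heavy
pairs in order of increasing $j$, and then of increasing $n$. Select $(n,\omega)$ if its window is disjoint from the
windows of all previously selected $(p,\omega')$ with $\omega'\supset\omega$. Adding the selected pairs to
$\mathcal T_k$ gives the covering property. It remains to prove \eqref{E:count}.

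A \emph{piece} is a quadruple $J=(l,m,u,v)$ with $0\le l\le m\le\infty$ and $u,v\in\D$. For finite $n\in[l,m]$, let
$$
B_n^J=S_{l,n}^\dagger\bar u,\qquad f_n^J=S_{n,m}v .
$$
When $m=\infty$ we ignore $v$ and put $f_n^J=f_n$. The \emph{energy} of $J$ is
$$
e_J=P\bigl[\one_{E_k^c}\,V\bigl(f_n^J,\overline{B_n^J}\bigr)\bigr].
$$
As in \eqref{E:conserved}, this does not depend on $n$. To \emph{cut $J$ at $n$ and $z$} is to replace it by
$J_-=(l,n,u,v')$ and $J_+=(n,m,v',v)$, where $v'=f_n^J(z)$. Computing all three energies at the index $n$, we see
from \eqref{E:cut} that
\begin{equation}\label{E:split}
e_{J_-}(z)+e_{J_+}(z)\le e_J(z)+2P[\one_{E_k}](z).
\end{equation}

Next, let $W=(l,m,u,v)$ be any piece for which $[l,m]$ is the window of a heavy pair $(n,\omega)$. Choose
$z\in Q_\omega$ with $\Delta_n(z)>\sigma_k$. By \eqref{H1}, the disks $S_{n,m}(z)\D$ and $S_{l,n}(z)^\dagger\D$ have
diameter $O(\exp(-c2^k/16))$. This is less than $\sigma_k/4$ when $K$ is large. The first disk contains $f_n(z)$ and
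$f_n^W(z)$, and the second contains $B_n(z)$ and $B_n^W(z)$. Hence $d(f_n^W,\overline{B_n^W})\ge\sigma_k/2$ at $z$.
Using \eqref{E:harm}, the bound $\rho^2\le V$, and Cauchy--Schwarz, we get
$$
\sigma_k\lesssim e_W(z)^{1/2}+P[\one_{E_k}](z).
$$
By \eqref{E:sigma}, \eqref{E:regular} and Harnack's inequality,
\begin{equation}\label{E:gain}
e_W\gtrsim\sigma_k^2\qquad\text{on $Q_\omega$.}
\end{equation}

Now run the walk over $\omega_0$, carrying along a finite stock of pieces. Initially the stock is the single piece
with $l=0$, $m=\infty$ and $u=a$. Its energy is at most $4M_k$, because $V\le2d$. At time $j$ we say that the walk
\emph{meets} the selected pairs $(n,\omega)$ of generation $j$ with $X_j\in\omega$, and we examine these in turn.
Suppose the window of such a pair is disjoint from all windows removed so far. Then it lies in the index range of a
piece in stock. Cut that piece at the two ends of the window, using the point $Z_j$, and \emph{remove} the middle
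piece.

By \eqref{E:split}, \eqref{E:gain}, \eqref{E:regular} and \eqref{E:sigma}, each removal lowers the total energy of the
stock, evaluated at $Z_j$, by at least $c'\sigma_k^2$ for some $c'>0$. A step of the walk preserves the conditional
expectation of this total, since each $e_J$ is a Poisson integral. The total is never negative. Therefore the number
$\mathcal N$ of removals obeys
$$
\Exp\{\mathcal N\}\lesssim M_k\sigma_k^{-2}.
$$

The window of every pair met by the walk intersects a removed window of no greater length. The selected pairs with
$X_\infty\in\omega$ have disjoint windows. An interval can intersect at most two disjoint closed intervals that are at
least as long as itself. So at most $2\mathcal N$ selected pairs satisfy both $X_j\in\omega$ and $X_\infty\in\omega$.
Taking expectations and using \eqref{E:hit1} proves \eqref{E:count}.
\end{proof}

\subsection{Summing over scales}
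We keep the setting of the previous subsection and put
$$
R=4+2\sup_nd(0,f_n(z_{\omega_0})).
$$
This is finite by \eqref{H3} and the Schwarz--Pick Lemma.

\begin{lemma}\label{L:local}
Let $K$ be large enough, and then $\omega_0$ short enough. For all $x\in\omega_0\cap\Omega_K$ outside a set of measure
at most $\frac12|\omega_0|$,
$$
\sup_n\,\diam\bigl\{f_n(x+iy):0<y\le|\omega_0|\bigr\}\lesssim\varepsilon_KR .
$$
\end{lemma}

\begin{proof}
For each $k\ge K$ and each $(p,\omega')\in\mathcal T_{k+1}$, apply Lemma~\ref{L:tree} with
$$
(F,G)=(f_p,B_p),\qquad\omega_*=\omega',\qquad\sigma=\sigma_k,\qquad q=\lceil C(2^k+R)\rceil .
$$
By \eqref{E:count}, if $C$ is large, the exceptional sets for a given $k$ have total measure at most
$2^{-k}|\omega_0|$. It therefore suffices to treat a regular $x$ lying outside all of them. Write $z_j=x+i2^{-j}$.

Suppose, for some $j^+\ge j_0$, that
\begin{equation}\label{E:boot}
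d(0,f_m(z_j))\le R\qquad\text{for all $m$ and all $j_0\le j\le j^+$.}
\end{equation}
We claim that then
\begin{equation}\label{E:claim}
d\bigl(f_n(z_{j_0}),f_n(z_{j^+})\bigr)\lesssim\varepsilon_KR\qquad\text{for all $n$.}
\end{equation}

Fix $n$ and define
$$
s_j=\sup\bigl\{\Delta_m(z):\ |m-n|\le2^j,\ z\in Q_{\omega_j(x)}\bigr\}.
$$
By \eqref{E:regular}, $s_j\le\sigma_K$. By \eqref{E:grad},
\begin{equation}\label{E:step}
\diam\{f_n(x+iy):2^{-j-1}\le y\le2^{-j}\}\lesssim s_j .
\end{equation}
For $k\ge K$, let $l_k=\max(j_0,2^k)$. Let $r_k$ be the least $j\in[l_k,j^+)$ with $s_j>\sigma_k$, or $j^+$ if there
is none. On $I_k=[l_k,r_k)$ we have $s_j\le\sigma_k$. Since $I_K=[j_0,j^+)$ and $I_k$ is empty for large $k$, every
$j\in[j_0,j^+)$ lies in some $I_k\setminus I_{k+1}$. Hence $[j_0,j^+)$ is covered by the intervals
\begin{equation}\label{E:cover}
I_k\cap[2^k,2^{k+1})\qquad\text{and}\qquad[r_{k+1},r_k),\qquad k\ge K,
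\end{equation}
both of which are contained in $I_k$. To prove \eqref{E:claim}, it is enough to show that $f_n(z_j)$ has diameter
$O((2^k+R)\sigma_k)$ as $j$ runs over either interval together with its right endpoint. For the first interval, this
is immediate from \eqref{E:step}.

Suppose the second interval is non-empty, and put $r=r_{k+1}$. Then $r\ge2^{k+1}$ and $s_r>\sigma_{k+1}$. By
Lemma~\ref{L:count}, there is $(p,\omega')\in\mathcal T_{k+1}$ with $\omega'\supset\omega_r(x)$ and
$|p-n|\le2^{k+r+3}$. We may choose an integer $D\lesssim k+R$ so that
\begin{equation}\label{E:near}
|p-n|\,2^{-j}\le\sigma_ke^{-2R}\qquad\text{for $j\ge r+D$.}
\end{equation}
The first $D$ steps and the last step contribute $O(D\sigma_k)$, by \eqref{E:step}.

Now let $r+D\le j<r_k$. Then $|p-n|\le2^j$, so $\Delta_p\le s_j\le\sigma_k$ on $Q_{\omega_j(x)}$. By
Lemma~\ref{L:tree} and \eqref{E:boot}, the points $f_p(z_j)$ with $j$ in this range have diameter
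$O((2^k+R)\sigma_k)$. By \eqref{E:transport} and \eqref{E:near}, there is an automorphism $U$, independent of $j$, with
$d(f_n(z_j),Uf_p(z_j))\lesssim\sigma_k$. So the points $f_n(z_j)$ obey the same bound, and \eqref{E:claim} is proved.

Finally, we remove the assumption \eqref{E:boot}. By the Schwarz--Pick Lemma, $d(0,f_n(z_{j_0}))\le\frac R2-1$, so
\eqref{E:boot} holds for $j^+=j_0$. For large $K$, the bound in \eqref{E:claim} is at most $\frac R2$. Thus
\eqref{E:boot} implies $d(0,f_n(z_{j^+}))\le R-1$ for all $n$, and hence \eqref{E:boot} for $j^++1$. By induction,
\eqref{E:claim} holds for every $j^+$. Intermediate heights are covered by \eqref{E:step}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:main}]
Define measurable functions
$$
\mathcal R(x)=\sup_{n,\,0<y\le1}d(0,f_n(x+iy)),\qquad
\mathcal O(x)=\lim_{h\downarrow0}\,\sup_n\,\diam\{f_n(x+iy):0<y\le h\}.
$$
Fix $K_0$. We must show that $\mathcal R<\infty$ and $\mathcal O=0$ almost everywhere on $\Omega_{K_0}$. The sets
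$\Omega_K$ increase with $K$. Letting $y\downarrow0$ in \eqref{E:thin} shows that $|f_0|<1$ almost everywhere on
$\Omega_{K_0}$. Thus almost every point of this set can serve as $x_0$.

Suppose $Y=\{x\in\Omega_{K_0}:\mathcal R(x)=\infty\}$ has positive measure, and take $x_0\in Y$ to be a point of
density. Lemma~\ref{L:local} gives $|Y\cap\omega_0|\le\frac12|\omega_0|$ for all short $\omega_0\ni x_0$, which is
absurd.

Suppose next that $Y=\{x\in\Omega_{K_0}:\mathcal O(x)>\varepsilon\}$ has positive measure for some $\varepsilon>0$.
Take a point of density $x_0$ with $\mathcal R(x_0)<\infty$. Then $R\le2\mathcal R(x_0)+6$ for every $\omega_0\ni x_0$.
For large $K$, the bound in Lemma~\ref{L:local} is therefore less than $\varepsilon$, and we reach the same
contradiction.
\end{proof}

\section{Circular case}

We now prove Theorem~\ref{T:C}. The standard facts used here are in \cite{Simon}. Write $\zeta=e^{iz}$, and let
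$f_n(z)$ be the $n$th Schur iterate of $\mu$, evaluated at $\zeta$. By Geronimus' Theorem, $f_n=S_nf_{n+1}$ with
\begin{equation}\label{E:Schur}
S_n(z)u=\frac{\alpha_n+\zeta u}{1+\bar\alpha_n\zeta u},\qquad\text{so that}\qquad
S_n(z)^\dagger u=\zeta\,\frac{u-\bar\alpha_n}{1-\alpha_nu}.
\end{equation}

\begin{lemma}
Under \eqref{E:loglog}, this system is admissible and $\log(2+d(0,f_0))\in L^\gamma(I)$.
\end{lemma}

\begin{proof}
As $S_n(x+iy)u=S_n(x)(e^{-y}u)$, we have $\kappa(S_n)=e^{-y}$, which gives \eqref{H1}. Also
$d(e^{-y}u,u)\le y/(1-|u|^2)$, which gives \eqref{H2}. Rakhmanov's Lemma, \cite[\S4.3]{Simon}, says that $\mu$ is
singular if $\limsup|\alpha_n|=1$. So $\sup|\alpha_n|<1$, and \eqref{H3} follows from
$d(\alpha_n,f_n(i))\le\artanh e^{-1}$.

For almost every $\theta$,
\begin{equation}\label{E:w}
w(\theta)=\frac{1-|f_0(\theta)|^2}{|1-e^{i\theta}f_0(\theta)|^2}.
\end{equation}
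Hence $d(0,f_0)\le\frac12|\log w|+\log|2/(1-e^{i\theta}f_0)|$. The last term is locally integrable, because
$1-\zeta f_0$ is a non-zero bounded analytic function.
\end{proof}

Proposition~\ref{P:main} now gives \eqref{E:concl} almost everywhere on $I$. Khrushchev's formula,
\cite[(1.18)]{Khr}, states that $w|\varphi_n|^2=(1-|f_n|^2)/|1-\beta_nf_n|^2$ almost everywhere, where
$\beta_n=\zeta\varphi_n/\varphi_n^*$ is unimodular. Therefore
$$
\bigl|\log\bigl(w(\theta)|\varphi_n(e^{i\theta})|^2\bigr)\bigr|\le2d(0,f_n(\theta)),
$$
which proves the first assertion. If $\alpha_n\to0$, then $f_n(z)\to0$ for each $z\in\HH$, by \eqref{E:Schur} and
\eqref{H1}. The uniformity in \eqref{E:concl} then gives $f_n(\theta)\to0$, and \eqref{E:modulus} follows.\qed

\section{Jacobi case}

We turn to Theorem~\ref{T:J}. Let $m_n(z)=\int(t-z)^{-1}\,d\mu_n(t)$, where $\mu_n$ is the spectral measure of the
Jacobi matrix with its first $n$ rows and columns deleted. Then
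$$
m_n=S_nm_{n+1},\qquad S_n(z)m=\frac1{b_{n+1}-z-a_{n+1}^2m}.
$$
We transfer these objects to the disk by $f_n=(m_n-i)/(m_n+i)$, but compute in $\HH$.

\begin{lemma}
Under \eqref{E:loglog}, this system is admissible and $\log(2+d(0,f_0))\in L^\gamma(I)$.
\end{lemma}

\begin{proof}
A bounded Jacobi matrix with $\liminf a_n=0$ has no absolutely continuous spectrum, \cite{Dom}. So $a_n$ is bounded
above and away from zero. The map $S_n(x+iy)$ is $m\mapsto a_{n+1}^2m+iy$ followed by an automorphism that does not
depend on $y$. This gives \eqref{H2}, because $\Im m\ge e^{-2d(i,m)}$.

The image of $\HH$ under $S_{n+1}(x+iy)$ is the Euclidean disk spanned by the segment $[0,i/y]$. Up to an
automorphism, the image under $S_{n,n+2}(x+iy)$ is therefore the disk spanned by $[iy,iy+ia_{n+1}^2/y]$. Computing its
hyperbolic diameter yields
$$
\frac{1-\kappa}{1+\kappa}=\frac y{(y^2+a_{n+1}^2)^{1/2}},
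$$
and so \eqref{H1}. The $\mu_n$ are probability measures on a fixed compact set, which gives \eqref{H3}.

Finally, $1-|f_0|^2=4\pi w/|m_0+i|^2$ almost everywhere, and $\log|m_0+i|$ is locally integrable.
\end{proof}

By Proposition~\ref{P:main}, for almost every $x\in I$ the numbers $m_n(x)$ stay in a compact subset of $\HH$. Let
$q_n$ be the solution of \eqref{E:Jacobi} with $q_0=0$ and $q_1=1/a_1$. Iterating the recurrence for $m_n$, and then
taking imaginary parts, gives
\begin{equation}\label{E:mn}
m_0=-\frac{q_n+a_nm_nq_{n-1}}{p_n+a_nm_np_{n-1}},\qquad
\pi w\,\bigl|p_n+a_nm_np_{n-1}\bigr|^2=\Im m_n .
\end{equation}
So the denominator and numerator in the first formula are bounded in $n$. Their imaginary parts show that $p_n(x)$ and
$q_n(x)$ are bounded, and these span all solutions.

If $a_n\to1$ and $b_n\to0$, then $I\subset(-2,2)$, and $m_n(z)$ converges in $\HH$ to the $m$-function of the free
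Jacobi matrix. By \eqref{E:concl}, $m_n(x)\to\frac12(-x+i\sqrt{4-x^2})$ for almost every $x\in I$. Substituting this
into the second formula in \eqref{E:mn} completes the proof.\qed

\section{A counterexample}

In this section we prove Theorem~\ref{T:X}. For real $\theta$, consider the displacement
$\mathcal D_{l,m}(\theta)=d(0,S_{l,m}(\theta)0)$ of the maps \eqref{E:Schur}. It is subadditive under concatenation.
Put $U_\alpha u=(\alpha+u)/(1+\bar\alpha u)$. Moving the rotations to one side shows that
\begin{equation}\label{E:gauge}
S_{l,m}(\theta)u=e^{-il\theta}\,U_{\alpha_le^{il\theta}}\circ\cdots\circ U_{\alpha_{m-1}e^{i(m-1)\theta}}
\bigl(e^{im\theta}u\bigr).
\end{equation}
In particular, multiplying $\alpha_n$ by $e^{-in\phi}$ translates $\mathcal D_{l,m}$ by $\phi$.

\begin{lemma}\label{L:stage}
There is $\delta_0>0$ with the following property. Let $N$ be odd and $N^{-1/4}\le\delta\le\delta_0$. Then there is a
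string of $2N^4$ coefficients, and a set $E\subset[0,2\pi)$ with $|E|\lesssim\delta$, such that for every $\theta$,
\begin{gather}
\label{E:quiet}\mathcal D_{0,2N^4}(\theta)\le CN^{-1/2}+2N^4\one_E(\theta),\\
\label{E:loud}\max_{l<m}\mathcal D_{l,m}(\theta)\ge\delta\log N-C .
\end{gather}
\end{lemma}

\begin{proof}
Write $N=2L+1$. The \emph{block} of strength $s$ is the string $\tanh(s/n)$, $-L\le n\le L$, with $0$ in the middle
position. By \eqref{E:gauge}, its map is
$$
T_s(u)=e^{iL\theta}\,(\Pi_-\Pi_+)\bigl(e^{i(L+1)\theta}u\bigr),
$$
where $\Pi_\pm$ are the matrices of Lemma~\ref{L:Fejer}, acting as M\"obius maps. By that lemma, $T_s(u)$ is analytic
for small complex $s$ and $|u|\le1$, and $T_s(u)=e^{iN\theta}u+O(|s|)$.

Let $E=\{\theta:|e^{iN\theta}-1|<C_1\delta\}$ with $C_1$ large, and suppose $\theta\notin E$. For $|s|<2\delta$,
Rouch\'e's Theorem shows that $T_s$ has a unique fixed point in $|u|<\frac14$. It is analytic in $s$ and vanishes at
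$s=0$. Its multiplier is $e^{iN\theta}+O(\delta)$.

Put $s(t)=\delta\sin\pi t$ for $0\le t\le1$, and let $g(t)$ and $\lambda(t)$ be the corresponding fixed point and
multiplier. Then $|1-\lambda|\ge\delta$, and Cauchy's estimates give $|g'|+|g''|\lesssim1$ and
$|\lambda'|\lesssim\delta$. Hence $h=\lambda g'/(1-\lambda)$ obeys $|h|+|h'|\lesssim1/\delta$.

The \emph{train} consists of $Q=2N^2$ consecutive blocks, of strengths $s(j/Q)$ for $0\le j<Q$. Set
$u_j=g(j/Q)+Q^{-1}h(j/Q)$, so that $|u_j|\le\frac13$. Since $\lambda(g'+h)=h$, Taylor's formula gives
$$
T_{s(j/Q)}(u_{j+1})=u_j+O(\delta^{-2}Q^{-2}).
$$
The maps $T_s$ are isometries for real $s$, so these errors merely add. As $u_0$ and $u_Q$ are $O(\delta^{-1}Q^{-1})$,
the displacement of the train is $O(\delta^{-2}Q^{-1})$ for $\theta\notin E$.

The train contains a block of strength $\delta$. For $|\theta|\le\pi/N$, the right half of that block has displacement
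at least $\delta\log N-C$, by \eqref{E:Pi}.

Our string consists of $N$ trains, with the coefficients of the $k$th multiplied by $e^{-2\pi ikn/N}$. This translates
its displacements by $2\pi k/N$, so \eqref{E:loud} holds for every $\theta$. The set $E$ is invariant under these
translations. Off $E$, the total displacement is thus $O(N\delta^{-2}Q^{-1})=O(N^{-1/2})$. On $E$, we use that each
coefficient contributes at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:X}]
Choose odd integers $N_k$ increasing so rapidly that $\delta_k=k/\log N_k$ obeys
$$
N_k^{-1/4}\le\delta_k\le2^{-k}\delta_0\qquad\text{and}\qquad\delta_k\,\Phi(5\log N_k)\le2^{-k}.
$$
Concatenate the corresponding strings from Lemma~\ref{L:stage}, and call the exceptional sets $E^{(k)}$. Almost every
$\theta$ lies in only finitely many of them.

Let $g_n=S_{0,n}0$. This is the Schur function of the sequence truncated at $n$, and $g_n\to f_0$ in $\HH$. By
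\eqref{E:quiet}, as $n$ runs through the ends of the strings, $g_n(\theta)$ is Cauchy for $d$ at almost every
$\theta$. By bounded convergence, its limit is $f_0(\theta)$. Thus
$$
d(0,f_0(\theta))\le C+\sum_k2N_k^4\one_{E^{(k)}}(\theta)<\infty\qquad\text{almost everywhere.}
$$

For $|\xi|=1$, let $\mu_\xi$ be the measure with coefficients $\xi\alpha_n$. Its Schur function is $\xi f_0$, so
\eqref{E:w} gives $|\log w_\xi|\le2d(0,f_0)$. This is bounded off $\bigcup E^{(k)}$. If $k$ is the last index with
$\theta\in E^{(k)}$, then $2+|\log w_\xi(\theta)|\le N_k^5$, provided the $N_k$ increase fast enough. Hence
$$
\int_0^{2\pi}\Phi\bigl(\log(2+|\log w_\xi|)\bigr)\,d\theta\lesssim\Phi(C)+\sum_k\delta_k\Phi(5\log N_k)<\infty .
$$
Since $|f_0|<1$ almost everywhere, \eqref{E:w} also shows that the average of $w_\xi(\theta)$ over $\xi$ is $1$. So for
almost every $\xi$, the absolutely continuous part of $\mu_\xi$ has full mass.

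By \eqref{E:loud} and the inequality $\mathcal D_{l,m}\le\mathcal D_{0,l}+\mathcal D_{0,m}$, for every $\theta$ some
subsequence of $g_n(\theta)$ converges to a point of the unit circle. The Bernstein--Szeg\H{o} formula for the
polynomials of $\mu_\xi$ reads
$$
|\varphi_n(e^{i\theta})|^2=\frac{|1-\xi e^{i\theta}g_n(\theta)|^2}{1-|g_n(\theta)|^2}.
$$
For each $\theta$, this is unbounded for all but at most one $\xi$. By Fubini's Theorem, $\mu_\xi$ has all the required
properties for almost every $\xi$.
\end{proof}

\appendix
\section{A product of matrices}

For integers $n\ne0$, let
$$
A_n=\exp\bigl(\tfrac sn\Sigma(n\theta)\bigr),\qquad
\Sigma(\phi)=\begin{pmatrix}0&e^{i\phi}\\e^{-i\phi}&0\end{pmatrix}.
$$
For real $s$, the matrix $A_n$ acts on $\D$ as $U_\alpha$ with $\alpha=e^{in\theta}\tanh(s/n)$. Write
$H_n=1+\frac12+\cdots+\frac1n$.

\begin{lemma}\label{L:Fejer}
Let $\Pi_+=A_1\cdots A_L$ and $\Pi_-=A_{-L}\cdots A_{-1}$. For $|\theta|\le\pi$, put
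$\nu=\min(L,\lfloor\pi/|\theta|\rfloor)$. Then for small complex $s$, uniformly in $L$ and $\theta$,
\begin{equation}\label{E:Pi}
\Pi_+=e^{sH_\nu\Sigma(0)}\bigl(1+O(|s|)\bigr)\qquad\text{and}\qquad\Pi_-\Pi_+=1+O(|s|).
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_n=e^{-sH_n\Sigma(0)}A_1\cdots A_n$, with $Y_0=1$. Then $Y_n=e^{-s\Sigma(0)/n}Y_{n-1}A_n$, and
$e^{-s\Sigma(0)/n}A_n=1+O(|s\theta|)$. So
$$
\|Y_n-1\|\le e^{2|s|/n}\|Y_{n-1}-1\|+C|s\theta| .
$$
For $|s|\le\frac14$, this yields $\|Y_\nu-1\|\lesssim|s\theta|\sum_{m\le\nu}(\nu/m)^{1/2}\lesssim|s|$.

For $\nu<n\le L+1$, let $R_n=\sum_{m=n}^L\frac sm\Sigma(m\theta)$. Summation by parts, as in \cite{Killip}, gives
$\|R_n\|\lesssim|s|/(n|\theta|)\lesssim|s|$. Consequently, for $\nu<n\le L$,
$$
A_n(1+R_{n+1})=(1+R_n)\Bigl(1+O\Bigl(\frac{|s|^2}{n^2|\theta|}\Bigr)\Bigr).
$$
The errors sum to $O(|s|^2)$, so $A_{\nu+1}\cdots A_L=1+O(|s|)$. This proves the first formula. The second follows from
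it, because $\Pi_-(\theta)=\Pi_+(-\theta)^{-1}$.
\end{proof}

\end{document}
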